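\documentclass{amsart}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{COUNTEREXAMPLES TO PESIN'S ENTROPY FORMULA BELOW H\"OLDER REGULARITY}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that Pesin's entropy formula fails for volume-preserving $C^1$-diffeomorphisms of closed manifolds. In dimension at least three it fails for every non-H\"older modulus of continuity of the derivative, so the classical hypothesis is optimal. On the two-torus there is an area-preserving $C^1$-diffeomorphism with nonzero Lyapunov exponents almost everywhere which is topologically conjugate to a translation.
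\end{abstract}

\maketitle

\section{Introduction}

Let $f$ be a $C^1$-diffeomorphism of a closed Riemannian manifold $M$ preserving the normalized volume $m$. Write $h_m(f)$ for its entropy and $\chi^+(x)$ for the sum of its positive Lyapunov exponents at $x$, counted with multiplicity. Ruelle's inequality \cite{Ruelle} bounds $h_m(f)$ by the integral of $\chi^+$. If $df$ is H\"older continuous, Pesin's entropy formula \cite{Pesin,Mane} gives the equality
\begin{equation}\label{pesin}
h_m(f)=\int\chi^+\,dm .
\end{equation}

Riquelme \cite{Riq1} showed that these two quantities can be pulled apart on noncompact manifolds. His diffeomorphisms have positive entropy but act locally like translations, so their derivative does not see the complexity of the orbits. For positive results in noncompact, singular or non-smooth settings, see \cite{KS,Riq2,LQ,CR,BCJ,PEF}.

On a closed manifold only the opposite defect can occur: the derivative could show an expansion that the orbits do not have. Whether this happens for volume-preserving maps of class $C^1$, the natural class for Ruelle's inequality, has to our knowledge remained open. The formula is known for $C^1$-generic conservative diffeomorphisms \cite{Tah,ST} and under domination assumptions \cite{ST,CCE}. The stable manifold theorem is known to fail in class $C^1$, along an orbit in Pugh's example \cite{Pugh} and for hyperbolic measures in those of Bonatti, Crovisier and Shinohara \cite{BCS}, but these examples do not concern an invariant volume.

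The purpose of this paper is to answer this question and to find the exact regularity that \eqref{pesin} requires. We say that $f$ is of class $C^{1,\omega}$ if $df$ has modulus of continuity $C\omega$ for some $C$ (see section 2.3).

\begin{theorem}\label{T1}
Let $M$ be a closed Riemannian manifold of dimension at least $3$, and let $\omega$ be a modulus of continuity which is not H\"older. For all $0\le h\le\chi<\infty$ there is a volume-preserving diffeomorphism $f$ of $M$, of class $C^{1,\omega}$, such that
$$h_m(f)=h\qquad\text{and}\qquad\int\chi^+\,dm=\chi .$$
If $h=0$, then $f$ can be chosen with zero topological entropy.
\end{theorem}

Thus Pesin's formula holds throughout the class $C^{1,\omega}$ if and only if $\omega$ is H\"older. For every other modulus, Ruelle's inequality is the only relation between its two sides. In dimension two we obtain an ergodic example in which all the exponents are nonzero.

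\begin{theorem}\label{T2}
There is an area-preserving $C^1$-diffeomorphism $f$ of $\T^2$ which is topologically conjugate to a minimal translation and whose Lyapunov exponents are nonzero almost everywhere. For every $\beta<1$, its derivative has modulus of continuity $C_\beta\exp(-|\log r|^\beta)$.
\end{theorem}

This diffeomorphism is uniquely ergodic and has zero entropy. It has no periodic point, and no two distinct orbits are asymptotic. Hence the entropy formula, the stable manifold theorem and Katok's theorem on periodic points \cite{Kat80} all fail for its area, although $df$ is much better than Dini continuous.

In the $C^1$ topology, the phenomenon occurs on surfaces wherever uniform hyperbolicity does not prevent it.

\begin{theorem}\label{T3}
Let $f$ be an area-preserving $C^1$-diffeomorphism of a closed connected surface which is not a $C^1$-limit of area-preserving Anosov diffeomorphisms. For every $\eps>0$ there is an area-preserving $C^1$-diffeomorphism $g$, $\eps$-close to $f$ in the $C^1$ topology, such that
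$$h_m(g)=0\qquad\text{and}\qquad\int\chi_g^+\,dm\ge\int\chi_f^+\,dm-\eps .$$
\end{theorem}

Katok's Bernoulli diffeomorphisms \cite{Kat79} and Theorems \ref{T2} and \ref{T3} therefore give counterexamples on every closed surface. Finally, in the noncompact setting of \cite{Riq1}, the loss of regularity can be sent to infinity, with a complete metric and a bounded derivative.

\begin{theorem}\label{T4}
There are a complete noncompact Riemannian $4$-manifold, flat outside a compact set, a $C^\infty$-diffeomorphism $f$ of it with $\|df^{\pm1}\|$ bounded, and an invariant probability measure $\mu$ with smooth positive density, such that $0=h_\mu(f)<\int\chi^+d\mu$.
\end{theorem}

Here is the mechanism. Imagine a system which spends $q$ steps applying a map $\Phi$ with exponentially large derivative, and the next $q$ steps undoing it. Between $\Phi$ and $\Phi^{-1}$ we insert perturbations which move points by at most $r$ and turn directions by about $\theta$. If $r$ is much smaller than $e^{-Cq}$, orbits still come back to where they started. The derivatives, however, no longer cancel, and they keep growing at the rate of $\Phi$, up to a loss of order $\log(1/\theta)/q$. After many cycles we have a longer word $\Phi'$. We undo it by running the perturbations backwards, and start again. We thus need a change of derivative of size $e^{-o(q)}$ at a scale below $e^{-Cq}$, for infinitely many $q$. This is exactly what a non-H\"older modulus allows.

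The approximation by conjugation is that of Anosov and Katok \cite{AK}. The fact that a little noise prevents cancellations in a product of matrices is well known from random dynamics, see \cite{Young,BXY}. Theorem \ref{T3} also relies on the theorem of Ma\~n\'e and Bochi \cite{Bochi}.

\begin{remark}
We do not know whether Theorem \ref{T1} holds on surfaces for every non-H\"older modulus. The examples in that theorem are supported in small balls, and are not ergodic.
\end{remark}

Section 2 collects some background and proves the perturbation lemma used throughout. In section 3 we build a skew product over a rotation, from which Theorems \ref{T1} and \ref{T4} are derived in section 4. Sections 5 and 6 contain the proofs of Theorems \ref{T2} and \ref{T3}.

\section{Preliminaries}

We write $\T=\R/\Z$ and $Q=[0,1]^2$. The letter $C$ denotes constants, which may change from line to line but never depend on the stage of an induction.

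\subsection{Entropy}
For a finite partition $\PP$ we have
$$h_m(f,\PP)=\inf_{n\ge1}\frac1nH_m\Big(\bigvee_{j<n}f^{-j}\PP\Big).$$
Each term on the right depends continuously on the $m$-preserving homeomorphism $f$ in the $C^0$ topology. If $(\PP_k)$ is an increasing sequence of partitions whose diameters tend to zero, then $h_m(f)=\lim h_m(f,\PP_k)$.

We will also use Bowen's inequality \cite[Theorem 17]{Bowen}. If a continuous map of a compact metric space has a factor, its topological entropy is at most that of the factor plus the supremum of the entropies of the fibres.

\subsection{Lyapunov exponents}
Put
$$L_n(f)=\frac1n\int\log\|df^n\|\,dm,\qquad L(f)=\inf_nL_n(f).$$
By the subadditive ergodic theorem, $L(f)$ is the integral of the top Lyapunov exponent. On a surface it equals $\int\chi^+dm$. Recall that $\|A\|=\|A^{-1}\|\ge1$ for a $2\times2$ matrix of determinant $\pm1$.

\begin{lemma}\label{blocks}
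Let $A_0,\dots,A_{N-1}$ be matrices of norm at most $e^\Lambda$, where $\Lambda\ge0$. For $1\le n\le N$,
$$\sum_{j=0}^{N-n}\log\|A_{j+n-1}\cdots A_j\|\ge n\big(\log\|A_{N-1}\cdots A_0\|-2n\Lambda\big).$$
\end{lemma}

\begin{proof}
For each residue modulo $n$, cut the long product into blocks of length $n$ starting at that residue, and two end pieces of length less than $n$. Add the $n$ resulting inequalities.
\end{proof}

After integration this gives $L_n(f)\ge L_N(f)-2n\Lambda/N$ when $\|df\|\le e^\Lambda$. Consequently, if $f_k\to f$ in the $C^1$ topology and $N_k\to\infty$, then
\begin{equation}\label{limit}
L(f)\ge\limsup_{k\to\infty}L_{N_k}(f_k).
\end{equation}

\subsection{Moduli of continuity}
A \emph{modulus of continuity} is a continuous, nondecreasing, concave function $\omega$ on $[0,\infty)$ with $\omega(0)=0$ and $\omega(1)=1$. It is \emph{H\"older} if $\omega(r)\le Cr^\beta$ on $[0,1]$ for some $\beta>0$. If it is not, then for every $\eps>0$ there are arbitrarily small $r$ with $\omega(r)\ge r^\eps$. By monotonicity these $r$ can be taken to be reciprocals of integers.

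Concavity gives $\min(1,s/r)\le\omega(s)/\omega(r)$. Hence, if a map $w$ satisfies $\|dw\|\le\delta$ and $\|d^2w\|\le\delta/r$, then
\begin{equation}\label{modulus}
\|dw(z)-dw(z')\|\le\frac{2\delta}{\omega(r)}\,\omega(|z-z'|).
\end{equation}

\subsection{A perturbation lemma}
Let $\kappa$ be positive and smaller than a suitable absolute constant, and let $0<\theta\le\kappa^4$. Choose a smooth function $\psi$, supported in the interior of $Q$ and equal to $1$ on $[\kappa,1-\kappa]^2$, whose derivatives of order $j\le3$ are at most $C\kappa^{-j}$. For $p\in\R^3$ with $|p|\le\theta$, let $u_p$ be the time-one map of the Hamiltonian
$$\psi(x)\big(p_1x_1+p_2x_2+\tfrac12p_3|x|^2\big).$$
It preserves area, and $u_p^{-1}=u_{-p}$. The Hamiltonian vector field has $C^2$ norm at most $C\theta\kappa^{-3}$, and $u_{ap}$ is its time-$a$ map. Therefore
\begin{equation}\label{size}
\big\|(a,x)\mapsto u_{ap}(x)-x\big\|_{C^2([0,1]\times Q)}\le C\theta\kappa^{-3},\qquad\|du_p\|\le2 .
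\end{equation}

Let $\CC$ be a finite family of squares in the plane with disjoint interiors, each identified with $Q$ by a similarity. We denote by $u_p^\CC$ the diffeomorphism which is a copy of $u_p$ on each square and the identity elsewhere.

\begin{lemma}\label{noise}
Let $\Omega\subset\R^2$ have finite positive area, and suppose that the squares of $\CC$ lie in $\Omega$ and cover all but a proportion $\kappa$ of it. Let $w:\Omega\to\R^2\setminus\{0\}$ and $A:\Omega\to GL_2(\R)$ be measurable, with $A$ and $A^{-1}$ bounded and $\|A\|\,\|A^{-1}\|\le e^\Gamma$. Then there is $p$ with $|p|\le\theta$ such that $u=u_p^\CC$ satisfies
$$\frac1{|\Omega|}\int_\Omega\log\frac{|A(u(x))\,du(x)\,w(x)|}{|w(x)|}\,dx\ \ge\ \frac1{|\Omega|}\int_\Omega\log\|A\|\,dx-9\kappa\Gamma-4\log\frac1\theta .$$
\end{lemma}

\begin{proof}
We may assume $|w|=1$. Take $p$ uniformly distributed in the ball of radius $\theta$, and put
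$$D(x,p)=\log\|A(u(x))\|-\log|A(u(x))\,du(x)\,w(x)| .$$
Since $u$ preserves $\Omega$ and its area, it suffices to bound the mean of $D$ by $9\kappa\Gamma+4\log(1/\theta)$. We always have $D\le\Gamma+\log2$. We use this bound unless $x$ lies in a square and corresponds to a point of $[2\kappa,1-2\kappa]^2$. The points so excluded form a proportion at most $9\kappa$ of $\Omega$.

Fix one of the other points and use the coordinates of $Q$. Let $J$ be the rotation by a right angle. Near $x$, the map $u$ is the rigid motion
$$x\mapsto e^{p_3J}x+\Big(\int_0^1e^{sp_3J}ds\Big)J(p_1,p_2).$$
So the map $p\mapsto(y,v)=(u(x),du(x)w(x))\in Q\times S^1$ is injective, with Jacobian at least $1/2$. The law of $(y,v)$ thus has density at most $C\theta^{-3}$.

For each $y$, the unit vectors $v$ with $|A(y)v|\le e^{-s}\|A(y)\|$ form a set of length at most $Ce^{-s}$. Hence $D(x,p)>s$ with probability at most $C\theta^{-3}e^{-s}$, and the expectation of $D(x,p)$ is at most $3\log(1/\theta)+C$. The constants are absorbed by the remaining $\log(1/\theta)$.
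\end{proof}

Note that the loss does not depend on the size of the squares, nor on any regularity of $A$ or $w$.

\section{A skew product over a rotation}

Fix a non-H\"older modulus $\omega$. In this section we construct a diffeomorphism
$$F(t,x)=(t+\alpha,g_t(x))$$
of $\T\times Q$. All the maps of $Q$ that appear preserve area and are the identity near the boundary.

\subsection{Choice of the scales}
Let $q_0=64$. Let $q_1\ge q_0^4$ be a large power of $2$, to be fixed in section 4.1.

\begin{lemma}\label{scales}
There are powers of two $q_2,q_3,\dots$, reciprocals of integers $r_0,r_1,\dots$ and an infinite set $\KK$ of indices such that
\begin{enumerate}
\item $q_k^4\le q_{k+1}\le q_k^8$ for $k\ge1$;
\item the numbers $\theta_k=\omega(r_k)\,q_{k+1}^{-10}$ satisfy $\sum_k\log(1/\theta_k)/q_k<\infty$;
\item $\log(1/r_k)/q_k\to\infty$ as $k\to\infty$ in $\KK$.
\end{enumerate}
\end{lemma}

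\begin{proof}
Starting from $2^s$, two steps obeying (1) can reach any $2^{s'}$ with $16s\le s'\le64s$. By iteration, every sufficiently large power of $2$ can be reached.

Suppose that $i-1$ elements of $\KK$ have been chosen. Take a very small reciprocal of an integer $r$ with $\omega(r)\ge r^{1/i^3}$, and the power of two $q$ with $iq\le\log(1/r)<2iq$. Continue the sequence until $q_k=q$, put $k$ in $\KK$, and set $r_k=r$. Then $\log(1/\omega(r_k))\le2q_k/i^2$. For $k\notin\KK$ set $r_k=1$. Property (3) is clear, and (2) follows because $\sum\log q_{k+1}/q_k$ converges by (1).
\end{proof}

Let $\CC_k$ be the subdivision of $Q$ into squares of side $r_k$. At stage $k$ we use the maps $u_p^{\CC_k}$ with $\kappa=1/q_{k+1}$ and $\theta=\theta_k$.

\subsection{Towers}
Let $\alpha=\sum_{k\ge0}1/q_k$, which is irrational. Its partial sum up to the index $k$ has denominator exactly $q_k$ and differs from $\alpha$ by at most $2q_k^{-4}$. Put
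$$J_k=\big(0,\ q_k^{-1}-q_k^{-2}\big),\qquad I_k=\big[2q_k^{-2},\ q_k^{-1}-3q_k^{-2}\big].$$
The arcs $J_k+j\alpha$, $0\le j<q_k$, are the \emph{floors} of the tower of level $k$. Each of the arcs $(i/q_k,(i+1)/q_k)$ contains exactly one of them, so they are disjoint. Choose a smooth function $a_k:J_k\to[0,1]$ with compact support, equal to $1$ on $I_k$, and of $C^2$ norm at most $Cq_k^4$.

\subsection{The fibre maps}
We construct by induction a smooth family $(H^k_t)_{t\in\T}$ of diffeomorphisms of $Q$, a diffeomorphism $\Phi_k$, and integers $0\le\sigma_k<\sigma_k'<q_k$. With the notation
$$g^k_t=H^k_{t+\alpha}(H^k_t)^{-1},\qquad U_k=I_k+\sigma_k\alpha,\qquad V_k=I_k+\sigma_k'\alpha,$$
they will satisfy
\begin{equation}\label{induction}
H^k_t=\id\ \text{ on }U_k,\qquad H^k_t=\Phi_k\ \text{ on }V_k,\qquad g^k_t=\id\ \text{ on }U_k\cup V_k .
\end{equation}

To start, let $(\varphi^s)$ be a smooth flow, supported in a disc inside $Q$, which turns the concentric circles at a speed depending on the radius. Let $\Phi_0=\varphi^T$, where $T\ge1$ will be large. For constants $c,C>0$ independent of $T$,
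\begin{equation}\label{start}
\|d\varphi^s\|\le CT\quad(|s|\le T),\qquad\int_Q\log\|d\Phi_0\|\ge c\log T-C .
\end{equation}
Put $H^0_{t+2\alpha}=H^0_{t+3\alpha}=\varphi^{Ta_0(t)}$ for $t\in J_0$, and $H^0=\id$ elsewhere. Then \eqref{induction} holds with $\sigma_0=0$ and $\sigma_0'=2$.

Suppose that stage $k$ is done. Consider the integers $0\le j<q_{k+1}$ such that $J_{k+1}+j\alpha\subset I_k$. There are at least $q_{k+1}|I_k|-2$ of them, and any two differ by at least $q_k$. Discard the last one. For the others, list the numbers $j+\sigma_k$ and $j+\sigma_k'$ in increasing order as
$$\tau_{-1}<\tau_0<\tau_1<\cdots .$$
The floor $J_{k+1}+\tau_i\alpha$ lies in $U_k$ for odd $i$ and in $V_k$ for even $i$. Let $n=n_k$ be the largest even integer such that $\tau_{2n+1}$ is defined. Then
\begin{equation}\label{count}
\Big(1-\frac6{q_k}\Big)\frac{q_{k+1}}{q_k}\le n_k\le\frac{q_{k+1}}{q_k}.
\end{equation}

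Let $p_1,\dots,p_n$ be vectors of norm at most $\theta_k$, to be chosen in section 4.1. For $t\in J_{k+1}$ and $1\le i\le n$, put $v_i=u^{\CC_k}_{a_{k+1}(t)p_i}$ and
\begin{equation}\label{insert}
g^{k+1}_{t+\tau_i\alpha}=v_i,\qquad g^{k+1}_{t+\tau_{2n+2-i}\alpha}=v_i^{-1}.
\end{equation}
Everywhere else put $g^{k+1}=g^k$.

We check that $g^{k+1}$ has the required form. Let $W_s=\id$ outside the tower of level $k+1$ and on its bottom floor, and continue up the tower by
\begin{equation}\label{recursion}
W_{s+\alpha}=(H^k_{s+\alpha})^{-1}\,g^{k+1}_s\,H^k_s\,W_s .
\end{equation}
By \eqref{induction}, $W$ changes only at the floors that appear in \eqref{insert}. There it is multiplied on the left by $v_i^{\pm1}$ if $i$ is odd, and by $\Phi_k^{-1}v_i^{\pm1}\Phi_k$ if $i$ is even. The indices $i$ and $2n+2-i$ have the same parity. So the second half of these factors cancels the first half, and $W$ is again the identity after the floor $\tau_{2n+1}$. It follows that \eqref{recursion} holds for all $s\in\T$. Moreover, $W$ is smooth because $a_{k+1}$ has compact support.

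We may therefore set $H^{k+1}_s=H^k_sW_s$. Finally let $\sigma_{k+1}=\tau_{-1}$, $\sigma_{k+1}'=\tau_{n+1}$, and
\begin{equation}\label{word}
\Phi_{k+1}=(\Phi_k^{-1}u_n)(\Phi_ku_{n-1})\cdots(\Phi_k^{-1}u_2)(\Phi_ku_1),\qquad u_i=u^{\CC_k}_{p_i}.
\end{equation}
Both $U_{k+1}$ and $V_{k+1}$ lie in $U_k$, in floors which are not modified by \eqref{insert}. Hence \eqref{induction} holds at stage $k+1$.

Let $\Lambda=\log(CT)+1$, with $C$ as in \eqref{start}. From $\|d\Phi_{k+1}\|_\infty\le(2\|d\Phi_k\|_\infty)^{n_k}$ and \eqref{count} we get
$$\frac1{q_k}\log\|d\Phi_k\|_\infty\le\log(CT)+\sum_j\frac{\log2}{q_j}\le\Lambda.$$
The same computation gives $\|dW_s\|\le e^{\Lambda q_{k+1}}$. Therefore, for all $k$ and $t$,
\begin{equation}\label{lip}
\|dg^k_t\|\le e^\Lambda,\qquad\|d\Phi_k\|\le e^{\Lambda q_k},\qquad\|dH^k_t\|\le e^{2\Lambda q_k}.
\end{equation}

\subsection{The diffeomorphism}
The modifications made after stage $k$ all take place over $U_k\cup V_k$. Thus $g^k_t$ is modified at most once for each $t$. Let $g_t$ be its final value. Denote by $F_k$ and $F$ the skew products defined by $g^k$ and $g$.

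\begin{prop}\label{regular}
The map $F$ is a volume-preserving diffeomorphism of class $C^{1,\omega}$. If the construction is run with $r_k=1$ for all $k$, then $F$ is of class $C^2$.
\end{prop}

\begin{proof}
Consider $w(t,x)=g^{k+1}_t(x)-g^k_t(x)$. On each modified floor and each square of $\CC_k$, it has the form
$$r_k\,(u_{\pm a_{k+1}(t)p_i}-\id)(x/r_k),$$
up to translations of the variables. By \eqref{size},
$$\|dw\|\le C\theta_kq_{k+1}^7,\qquad\|d^2w\|\le C\theta_kq_{k+1}^7/r_k .$$
By \eqref{modulus} and the definition of $\theta_k$, the $C^{1,\omega}$ norm of $w$ is at most $Cq_{k+1}^{-3}$. If $r_k=1$, so is its $C^2$ norm. These bounds are summable. The limit $F$ is a $C^1$ bijection with Jacobian $1$, hence a diffeomorphism.
\end{proof}

\section{Proofs of Theorems \ref{T1} and \ref{T4}}

\subsection{Computation of Lyapunov exponents}
Write $g_t^{(n)}=g_{t+(n-1)\alpha}\cdots g_t$ and
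$$\ell_n(t)=\int_Q\log\|dg_t^{(n)}\|\,dx,\qquad e_k=\frac1{q_k}\int_Q\log\|d\Phi_k\|\,dx .$$

\begin{prop}\label{positive}
The parameters $q_1$, $T$ and the vectors $p_i$ can be chosen so that $\int\ell_n\,dt\ge n$ for every $n$. In particular, $F$ has a positive Lyapunov exponent on a set of positive volume.
\end{prop}

\begin{proof}
At stage $k$, fix a unit vector $\xi$ and choose $p_1,\dots,p_{n_k}$ one after the other. Let $\Psi$ be the composition of the first $i-1$ brackets of \eqref{word}, counted from the right. We take the vector $p_i$ given by Lemma \ref{noise} with
$$\Omega=Q,\qquad w=(d\Psi\,\xi)\circ\Psi^{-1},\qquad A=d(\Phi_k^{\pm1}),\qquad\Gamma=2\Lambda q_k ,$$
the sign being that of the $i$-th bracket. For either sign, the integral of $\log\|A\|$ is $e_kq_k$. Since $\Psi$ preserves area, adding the resulting inequalities gives
$$q_{k+1}e_{k+1}\ge\int_Q\log|d\Phi_{k+1}\,\xi|\ge n_k\Big(q_ke_k-\frac{18\Lambda q_k}{q_{k+1}}-4\log\frac1{\theta_k}\Big).$$
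By \eqref{count},
$$e_{k+1}\ge\Big(1-\frac6{q_k}\Big)e_k-\frac{18\Lambda}{q_{k+1}}-\frac4{q_k}\log\frac1{\theta_k}.$$
The product of the factors $1-6/q_k$ exceeds $1/2$. So, by \eqref{start} and Lemma \ref{scales}(2),
$$e_k\ge\frac{c\log T-C}{128}-\frac{36\Lambda}{q_1}-C_1,$$
where $C_1$ depends on the scales but not on $T$. Recall that $\Lambda=\log T+C$. We first fix $q_1>10^4/c$, then the scales, and then $T$ so large that $e_k\ge1$ for all $k$.

Let $t\in U_k$ and $N=\sigma_k'-\sigma_k\le q_k$. Among the points $t+j\alpha$ with $0\le j<N$, only the first lies in $U_k\cup V_k$. By \eqref{induction} we have $g_t^{(N)}=\Phi_k\circ g_t$, and hence $\ell_N(t)\ge q_k-\Lambda$. In particular $N\to\infty$ with $k$. For fixed $n$, Lemma \ref{blocks} gives
$$\frac1N\sum_{j=0}^{N-n}\ell_n(t+j\alpha)\ge n\,\frac{q_k-\Lambda-2n\Lambda}{N}\ge n-o(1).$$
The function $\ell_n$ is continuous and the rotation is uniquely ergodic, so the left-hand side tends to $\int\ell_n\,dt$.
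\end{proof}

This proof does not use Lemma \ref{scales}(3). It also applies when $r_k=1$ for all $k$.

\subsection{Computation of the entropy}

\begin{prop}\label{zero}
With the scales of Lemma \ref{scales}, the topological entropy of $F$ is zero.
\end{prop}

\begin{proof}
The maps $W_s$ of stage $k$ are products of at most $q_{k+1}$ factors $v_i^{\pm1}$ or $\Phi_k^{-1}v_i^{\pm1}\Phi_k$. By \eqref{lip}, each factor moves points by at most $2r_ke^{\Lambda q_k}$.

From the fibre over $t$ to the fibre over $t'=t+n\alpha$, the maps $F_k^n$ and $F_{k+1}^n$ act by
$$H^k_{t'}(H^k_t)^{-1}\qquad\text{and}\qquad H^k_{t'}W_{t'}W_t^{-1}(H^k_t)^{-1}$$
respectively. So, \emph{for every} $n$, the first map is $e^{4\Lambda q_k}$-Lipschitz, and the second is uniformly within
$$\eta_k=4q_{k+1}r_ke^{3\Lambda q_k}$$
of the first. By Lemma \ref{scales}, $\eta_k\to0$ along $\KK$.

Fix $\eps>0$ and $k\in\KK$ with $2\eta_k<\eps$. The maps $F$ and $F_{k+1}$ differ only over $U_{k+1}\cup V_{k+1}$. An orbit of the rotation visits each of these two arcs at most once every $q_{k+1}$ steps. Given $t$, we can thus cut the time interval $[0,n)$ into at most $2n/q_{k+1}+3$ pieces on which the $F$-orbits over $t$ are $F_{k+1}$-orbits.

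Partition $Q$ into squares of diameter at most $\eps e^{-4\Lambda q_k}$, and record the square containing the orbit at the beginning of each piece. Two orbits over $t$ with the same record remain within distance $\eps+2\eta_k<2\eps$. The number of $(n,2\eps)$-separated points in a fibre therefore grows at an exponential rate of at most
$$\frac4{q_{k+1}}\Big(4\Lambda q_k+\log\frac C\eps\Big).$$
This tends to zero along $\KK$. So every fibre has zero entropy, and Bowen's inequality concludes the proof.
\end{proof}

\subsection{Arbitrary manifolds}

\begin{proof}[Proof of Theorem \ref{T1}]
Let $d=\dim M$. Let $B$ be the closed unit ball of $\R^{d-3}$, and let $b:\R^{d-3}\to[0,1]$ be smooth, supported in the interior of $B$ and equal to $1$ near $0$. When $d=3$, this variable is absent.

For $z\in\R^{d-3}$, repeat the construction of section 3 with $T$ and all the vectors $p_i$ multiplied by $b(z)$. The cancellations and the upper bounds are unaffected. We get maps $g_{t,z}$, which we extend by the identity outside $Q$. The estimates in Proposition \ref{regular} hold jointly in $(t,x,z)$. Proposition \ref{zero} holds for every $z$, and Proposition \ref{positive} holds for $z$ near $0$.

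Let $\rho$ be a smooth compactly supported function on $\R^2\times\R^{d-3}$, equal to $1$ on $Q\times B$, and put
$$\widetilde F(t,x,z)=\big(t+\alpha\rho(x,z),\ g_{t,z}(x),\ z\big).$$
This is a compactly supported volume-preserving $C^{1,\omega}$-diffeomorphism of $\T\times\R^{d-1}$, with $\int\chi^+>0$. Every ergodic measure is carried either by a set $\T\times Q\times\{z\}$ with $z\in B$, or by a circle on which $\widetilde F$ is a rotation. By the variational principle, $\widetilde F$ has zero topological entropy.

A neighbourhood of the support of $\widetilde F$ embeds in $\R^d$ with constant Jacobian: replace the coordinates $(t,x_1)$ by $\sqrt{x_1+R}\,e^{2\pi it}$, for large $R$. Composing with a homothety and a volume-preserving chart, we transplant $\widetilde F$ into any given ball of $M$, and extend it by the identity. The integral of $\chi^+$ is proportional to the volume of the image, which can be any sufficiently small positive number. Taking powers, we obtain every positive value of $\int\chi^+dm$, always with zero topological entropy.

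The same procedure with $r_k\equiv1$ gives $C^2$-diffeomorphisms supported in a ball, again with any prescribed positive value of $\int\chi^+dm$. For these, \eqref{pesin} holds. Now take two disjoint balls. In one, put a map of the first kind with integral $\chi-h$. In the other, put a map of the second kind with integral $h$. If a prescribed value is zero, use the identity. Entropies and integrated exponents add, and the theorem follows.
\end{proof}

\subsection{A smooth noncompact example}

\begin{proof}[Proof of Theorem \ref{T4}]
Identify the opposite sides of $Q$, so that the fibre becomes $\T^2$. By construction, $g_t$ is the time-one map of a divergence-free vector field $\sum_kY^k_t$, where $Y^k$ accounts for the modification made in passing to $g^k$. The fields $Y^k$ are smooth and have disjoint supports in $t$. For $k\ge1$, the $C^1$ norm of $Y^k$ in $(t,x)$ is at most $Cq_k^{-3}$, as in Proposition \ref{regular}. The support of $Y^{k+2}$ lies over $U_k$, and the nested arcs $U_k$ shrink to a point $t_\infty$.

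On a second two-torus $\Sigma$, consider the constant vector field $X=(\alpha,1)$. Use flow-box coordinates $(t,s)\in\T\times(-\frac12,\frac12)$ in which $X=\partial_s$. Choose a smooth function $\gamma$ of integral $1$, supported in $(-1,1)$, and put
$$Y(t,s,x)=\sum_kq_k\,\gamma(q_ks)\,Y^k_t(x).$$
This series converges in the $C^1$ topology. Its sum is smooth outside the fibre over $\zeta_0=(t_\infty,0)$. The field $X+Y$ on $\Sigma\times\T^2$ preserves volume, and its first return map to $\{s=-\frac12\}$ is $F$.

Let $\varrho$ be a smooth positive function on $\Sigma\setminus\{\zeta_0\}$, equal to $|\zeta-\zeta_0|$ near $\zeta_0$. Give $(\Sigma\setminus\{\zeta_0\})\times\T^2$ the metric $\varrho^{-2}|d\zeta|^2+|dx|^2$. It is complete, and its end is a flat cylinder. In the coordinate $\log(\zeta-\zeta_0)$, the smooth field $Z=\varrho\,(X+Y)$ is bounded and has bounded derivative. So $Z$ is complete, and its time-one map $f$ is smooth with $\|df^{\pm1}\|$ bounded. It preserves the finite measure $\varrho^{-1}d\zeta\,dx$, whose normalization we call $\mu$.

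Modulo a null set, the flow of $Z$ is a suspension over $F$ with an integrable roof function depending only on $t$. By Abramov's formula and Proposition \ref{zero}, $h_\mu(f)=0$. At the $n$-th return, the derivative along the fibre is $dg^{(n)}_t$, and the return times grow linearly almost everywhere. Proposition \ref{positive} then gives $\int\chi^+d\mu>0$.
\end{proof}

\section{Proof of Theorem \ref{T2}}

On $\T^2$ there is no spare coordinate to tell the system when to run backwards. We use the symmetry $z\mapsto-z$ instead. Denote by $R_\alpha$ the translation by $\alpha\in\T^2$. For large $q$, put
$$n(q)=\lfloor q/\log^2q\rfloor,\qquad\theta(q)=e^{-q/\log^3q},\qquad K(q)=e^{q\log^2q}.$$
Fix a large number $q_0$. We say that $(H,\alpha)$ is \emph{$(q,\lambda)$-good} if $H$ is a smooth, odd, area-preserving diffeomorphism of $\T^2$, the first and second derivatives of $H^{\pm1}$ are at most $K(q)$, and the map $f=HR_\alpha H^{-1}$ satisfies
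$$L_{n(q)}(f)\ge\lambda .$$

\subsection{The inductive step}

\begin{prop}\label{step}
Let $q\ge q_0$ and $\frac12\le\lambda\le1$. Let $(H,\alpha)$ be $(q,\lambda)$-good with $\|df\|\le\frac34e^{q_0}$, and put $P=e^{q\log^3q}$. Then there are $q'\in[P^2,8P^2]$ and a $(q',\lambda-7/\log q)$-good pair $(H',\alpha')$ with the following properties.
\begin{enumerate}
\item The vector $\alpha'$ has order $q'$, generates a $1/P$-dense subgroup, and is within $4/P$ of $\alpha$.
\item The maps $H'$ and $H'^{-1}$ are uniformly within $P^{-1/2}$ of $H$ and $H^{-1}$.
\item The map $f'=H'R_{\alpha'}H'^{-1}$ is within $Ce^{q_0}\sqrt{\theta(q)}$ of $f$ in the $C^1$ topology, and $\|d^2f'\|\le P^C$.
\end{enumerate}
\end{prop}

\begin{proof}
Write $n,\theta,K$ for $n(q),\theta(q),K(q)$. Each of $n$, $1/\theta$ and $K$ is $P^{o(1)}$ as $q\to\infty$. We call a quantity \emph{negligible} if it is at most $P^{-1+o(1)}$.

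\emph{A symmetric tower.} Choose primes $a\in(P,2P]$ and $b\in(2P,4P]$, and put $q'=ab=2N+1$. Choose $\alpha'$ within $4/P$ of $\alpha$, with coordinates that are nonzero multiples of $1/a$ and $1/b$ respectively. Then (1) holds. Let
$$\Delta=\Big(-\frac1{2a},\frac1{2a}\Big)\times\Big(-\frac1{2b},\frac1{2b}\Big).$$
The floors $\Delta+j\alpha'$, $|j|\le N$, tile $\T^2$. Put $D_j=dH(j\alpha')$. As $H$ is odd, $D_{-j}=D_j$. On the floors $j$ and $-j$, the difference $dH-D_j$ is negligible.

The function $z\mapsto\log\|dH(z+n\alpha)\,dH(z)^{-1}\|$ has integral $nL_n(f)\ge\lambda n$. Its Lipschitz constants in $z$ and in $\alpha$ are $P^{o(1)}$. So the numbers
$$c_j=\log\|D_{j+n}D_j^{-1}\|,\qquad j\in\Z/q'\Z,$$
have mean at least $\lambda n$, up to a negligible error. Moreover $c_{-j-n}=c_j$ and $0\le c_j\le2\log K$. It follows that $\sum_{j=1}^{N-n}c_j\ge N(\lambda n-1)$. Selecting a residue modulo $n$, we find integers $1\le j_0<\dots<j_s\le N$, with consecutive differences equal to $n$, such that
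\begin{equation}\label{residue}
\sum_{i<s}c_{j_i}\ge N\Big(\lambda-\frac1n\Big),\qquad s\le\frac Nn .
\end{equation}

\emph{The perturbations.} Let $\kappa=q^{-2}$. For $i<s$, let $\CC_i$ consist of the squares of the grid $P^{-2}\Z^2$ contained in the parallelogram $D_{j_i}\Delta$. They cover all but a negligible proportion of it. Identify them with $Q$ in a way which is symmetric under $z\mapsto-z$. Then
$$v_i=D_{j_i}^{-1}\circ u^{\CC_i}_{p_i}\circ D_{j_i}$$
is an odd, compactly supported diffeomorphism of $\Delta$. For $0\le j\le N$, let $W_j$ be the composition, in increasing order of $i$, of the $v_i$ with $j_i\le j$.

The matrix $D_{j_s}\,dW_N\,D_{j_0}^{-1}$ is the product of the matrices $(D_{j_{i+1}}D_{j_i}^{-1})\,du_{p_i}^{\CC_i}$, evaluated at the successive points. Choose the $p_i$ one after the other as in Proposition \ref{positive}, applying Lemma \ref{noise} with $\Omega=D_{j_i}\Delta$, the constant matrix $A=D_{j_{i+1}}D_{j_i}^{-1}$, and $\Gamma=4\log K$. Since $9\kappa\Gamma\le1$, \eqref{residue} gives
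\begin{equation}\label{growth}
\begin{aligned}
\frac1{|\Delta|}\int_\Delta\log\|D_{j_s}\,dW_N\,D_{j_0}^{-1}\|&\ge N\Big(\lambda-\frac{2+4\log(1/\theta)}n\Big)\\
&\ge N\Big(\lambda-\frac5{\log q}\Big).
\end{aligned}
\end{equation}

\emph{The new conjugacy.} Define $H'=H\circ\phi$, where
$$\phi(z+j\alpha')=W_{|j|}(z)+j\alpha'\qquad(z\in\Delta,\ |j|\le N).$$
The diffeomorphism $\phi$ is odd and preserves each floor, which gives (2). The first and second derivatives of each $v_i^{\pm1}$ are at most $P^3$, and there are fewer than $q'$ of these maps. Hence the first and second derivatives of $H'^{\pm1}$ are at most $P^{Cq'}\le K(q')$.

We have $\phi R_{\alpha'}\phi^{-1}=v^+R_{\alpha'}v^-$. Here $v^+$ acts as $v_i$ on the floor $j_i$, the map $v^-$ acts as $v_i^{-1}$ on the floor $-j_i$, and both are the identity elsewhere. Thus
$$f'=(Hv^+H^{-1})\,(HR_{\alpha'}H^{-1})\,(Hv^-H^{-1}).$$
The middle factor has second derivatives $P^{o(1)}$, and its $C^1$ distance to $f$ is negligible. The outer factors move points by a negligible amount. Because $D_{-j_i}=D_{j_i}$, their derivatives are, up to a negligible error, either the identity or $d(u^{\CC_i}_{p_i})^{\pm1}$. By \eqref{size} these are within $C\theta q^6\le\sqrt\theta$ of the identity. This proves (3), and also that $\|df'\|\le e^{q_0}$.

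\emph{The exponent.} The map $f'^N$ sends $H'(\Delta)$ to the image under $H'$ of the floor $N$. Its derivative there is $dW_N$, multiplied on both sides by matrices of norm at most $K$. Likewise, on the image of the floor $-N$, the derivative of $f'^N$ is $dW_N^{-1}$ up to such factors. By \eqref{growth}, the mean of $\log\|df'^N\|$ on each of these two sets is at least $N(\lambda-6/\log q)$.

Apply Lemma \ref{blocks} to both halves of the tower, with blocks of length $n'=n(q')$. Each floor has area $1/q'$, so
$$L_{n'}(f')\ge\frac2{q'}\Big(N\Big(\lambda-\frac6{\log q}\Big)-2n'q_0\Big)\ge\lambda-\frac7{\log q}.$$
In the last inequality we used $n'q_0/q'\le q_0/\log^2q'\le1/q$.
\end{proof}

\subsection{Passage to the limit}
Let $n_0=n(q_0)$, and put
$$H_0(x,y)=(x,\ y+e^{n_0}\sin2\pi x),\qquad\alpha_0=\Big(\frac1{2n_0},0\Big).$$
Then $f_0^{n_0}(x,y)=(x+\frac12,\ y-2e^{n_0}\sin2\pi x)$. It follows that $(H_0,\alpha_0)$ is $(q_0,1)$-good. Also $\|df_0\|\le\frac12e^{q_0}$.

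If $q_0$ is large, Proposition \ref{step} can be iterated indefinitely. Indeed, the losses $7/\log q_k$ add up to less than $1/2$, and the changes in the derivative add up to less than $\frac14e^{q_0}$. We obtain sequences $H_k$, $\alpha_k$, $q_k$, $P_k$ and $f_k$.

By (2), the maps $H_k$ and their inverses converge uniformly, so $H=\lim H_k$ is an area-preserving homeomorphism. By (1), $\alpha_k$ converges to some $\alpha$, and $q_k|\alpha-\alpha_k|\to0$. The multiples of $\alpha$ are therefore dense. By (3), $f_k$ converges in the $C^1$ topology to an area-preserving diffeomorphism, which must be $f=HR_\alpha H^{-1}$. It is ergodic, and \eqref{limit} gives $L(f)\ge1/2$. So its exponents are $\pm L(f)\ne0$ almost everywhere.

It remains to estimate the modulus of continuity. Put $w_k=f_{k+1}-f_k$. By (3), for large $k$,
$$\|dw_k\|\le\delta_k=\exp\big(-q_k^{1-o(1)}\big),\qquad\|d^2w_k\|\le A_k=\exp\big(q_k^{1+o(1)}\big).$$
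Fix $\beta<1$ and let $0<r<1$. If $r\ge A_k^{-3}$, then $|\log r|^\beta\le(3\log A_k)^\beta=o(\log(1/\delta_k))$. If $r<A_k^{-3}$, then $A_kr\le A_k^{-1/2}r^{1/2}$. In both cases, for $k$ large independently of $r$,
$$\min(2\delta_k,A_kr)\le2^{-k}\exp(-|\log r|^\beta).$$
Summing over $k$ completes the proof of Theorem \ref{T2}. \hfill$\square$

\section{Proof of Theorem \ref{T3}}

In this section we do not undo the perturbations by hand. We rely on two generic properties of area-preserving $C^1$-diffeomorphisms of a closed connected surface. By \cite[Theorem A]{Bochi}, a generic one is either Anosov or has zero Lyapunov exponents almost everywhere. By \cite{Rob}, a generic one has only countably many periodic points.

\subsection{Prolonging a finite-time exponent}

\begin{lemma}\label{prolong}
Given $\Lambda,\delta,\eps>0$, there is $n_0$ with the following property. Let $f$ be an area-preserving $C^1$-diffeomorphism with $\|df\|\le e^\Lambda$, whose periodic points form a null set. For all $n\ge n_0$ and $T\ge1$ there are area-preserving diffeomorphisms $g$, arbitrarily $C^0$-close to $f$ and $\delta$-close to $f$ in the $C^1$ topology, such that
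$$L_T(g)\ge L_n(f)-\eps .$$
\end{lemma}

\begin{proof}
Up to a null set, cut the surface into finitely many open pieces, each relatively compact in an area-preserving chart, and place the pieces side by side in the plane. Norms computed in these coordinates differ from the Riemannian ones by bounded factors. Choose $\kappa$ with $18\kappa\Lambda<\eps/4$, and then $\theta\le\kappa^4$ with $e^\Lambda\theta\kappa^{-3}$ much smaller than $\delta$.

Let $s$ be a large integer. Rokhlin's lemma gives a set $B$ whose first $sn$ iterates are disjoint and cover measure at least $1-1/s$. We may take $B$ open, by passing to a compact subset and thickening it. For some $0\le j<n$, the sets $\Omega_i=f^{j+in}(B)$ satisfy
$$\sum_{i=0}^{s-2}\int_{\Omega_i}\log\|df^n\|\,dm\ge L_n(f)-\frac{2\Lambda}s .$$
For $i\le s-2$, fill all but a proportion $\kappa$ of $\Omega_i$ by a family $\CC_i$ of small squares. Let $g=f\circ u$, where $u=u^{\CC_i}_{p_i}$ on $\Omega_i$ and $u=\id$ elsewhere. If the squares are small enough, $g$ is as close to $f$ as required.

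On $\Omega_i$ we have $g^n=f^n\circ u$. Choose the $p_i$ successively by Lemma \ref{noise}, with $A=df^n$ and $\Gamma=2n\Lambda+C$. Since $s\,m(B)\le1/n$, for $N=n(s-1)$ we get
$$\int_{\Omega_0}\log\|dg^N\|\,dm\ge L_n(f)-\frac{2\Lambda}s-18\kappa\Lambda-\frac{4\log(1/\theta)+C}n .$$
We choose $n_0$ so that the last term is less than $\eps/4$.

The sets $g^l(\Omega_0)$, $0\le l\le N$, are disjoint. By Lemma \ref{blocks},
$$L_T(g)\ge\int_{\Omega_0}\log\|dg^N\|\,dm-2T(\Lambda+C)\,m(B).$$
Since $m(B)\le1/s$, it suffices to take $s$ large.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem \ref{T3}]
After decreasing $\eps$, we may assume that the closed $\eps$-ball around $f$, in the space of area-preserving $C^1$-diffeomorphisms, is complete and contains no Anosov map. Let $e^\Lambda$ bound the derivatives in this ball. Put $\eps_k=2^{-k-3}\eps$, and choose integers $n_k\to\infty$ for which Lemma \ref{prolong} applies with both tolerances equal to $\eps_k$. Fix an increasing sequence of finite partitions $\PP_k$ whose diameters tend to zero.

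Start from $f_0=f$, so that $L_{n_0}(f_0)\ge L(f)$. Given $f_k$, choose a diffeomorphism $f_k'$ having both generic properties, $\eps_k$-close to $f_k$, and such that $L_{n_k}(f_k')\ge L_{n_k}(f_k)-\eps_k$. Its exponents vanish almost everywhere, so $h_m(f_k')=0$ by Ruelle's inequality. By section 2.1 there is a closed $C^0$-neighbourhood $\mathcal V_k$ of $f_k'$ on which $h_m(\cdot,\PP_k)\le2^{-k}$. Lemma \ref{prolong}, with $T=n_{k+1}$, gives $f_{k+1}$ which is $\eps_k$-close to $f_k'$ and satisfies
$$L_{n_{k+1}}(f_{k+1})\ge L_{n_k}(f_k)-2\eps_k .$$
Both perturbations can be taken arbitrarily small in the $C^0$ topology. We can therefore arrange that all the later maps lie in the interior of $\mathcal V_k$.

The sequence $f_k$ converges in the $C^1$ topology to a diffeomorphism $g$ within $\eps$ of $f$. It belongs to every $\mathcal V_k$, so $h_m(g)=\lim h_m(g,\PP_k)=0$. Finally, \eqref{limit} gives $L(g)\ge L(f)-\eps$.
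\end{proof}

\end{document}
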